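# Exact rank inference and efficient estimation under measurement errors of unknown distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** The usual R-estimators of a regression slope are biased when the regressors are measured with error. We show that the linear model with independent measurement errors nevertheless has an exact sign symmetry, which involves four observations at a time. It yields a signed-rank confidence region for the slope that is valid for every sample size, every design and all error distributions, without replicates or instruments. For random regressors satisfying a nonnormality condition, the region has diameter $O_p(n^{-1/2})$. The same symmetry carries all the information about the slope: we determine the exact local asymptotic minimax risk when the distributions of the regressors and of both errors are unknown, and construct an estimator that attains it. The errors need no moments, densities or symmetry.

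**Keywords:** errors in variables; local asymptotic minimax; measurement error; R-estimate; semiparametric efficiency; signed-rank test

## 1. Introduction

In chemistry, astronomy, epidemiology and economics, an explanatory variable is often known only through a noisy reading. A regression on such readings misses the true slope, however large the sample. The standard corrections require a second reading, an instrument or the error distribution, and often none of these is available.

The problem goes back to Adcock [1]; see the monographs [8, 13]. For one regressor, a nonzero slope and independent errors, Reiersøl [24] proved that the slope is identified if the true regressor is not normal. Geary [14] estimated it from higher cumulants, and further estimators were given by Neyman [22], Spiegelman [26], and Erickson and Whited [10]. Ben-Moshe [3] studied identification with several regressors and obtained a root-$n$ estimator under exponential moments. Nghiem, Byrd and Potgieter [23] dispensed with moments for symmetric errors and asymmetric regressors. Asymptotic inference based on moments is developed further in [2, 6].

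These results do not say how accurately the slope can be estimated. Bickel and Ritov [5] answered that question for *normal* errors; see also [12, 21]. With unknown error distributions, the model has more independent sources than observed coordinates, so the efficiency theory of independent component analysis [9] does not apply either. To our knowledge, neither a sharp bound nor an efficient estimator has been found for it.

*Rank procedures* have had partial success. Distribution-free regions for a line were proposed by Hemelrijk [16] and Theil [27], but we know of no exact region that has been shown to shrink under Reiersøl's condition. Rank tests of a zero slope keep their level under measurement errors [18]. Jurečková, Koul, Navrátil and Picek [17] showed that the associated R-estimators are biased even for slopes of order $n^{-1/2}$, whatever the scores. They concluded that removing the bias requires further information on the errors.

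The present paper solves both the exact inference problem and the efficiency problem in the model of [17]. Theorems 2.1 and 2.2 give an exact rank confidence region of root-$n$ size, and a root-$n$ consistent R-estimator. Theorems 2.3 and 2.4, the main result, give an estimator and a matching local asymptotic minimax bound.

Several tools are borrowed. Differencing a log characteristic function to remove independent components is classical [19], and its differential form underlies [3]. Efficient estimation from characteristic functions, and the regularization we use, come from [7, 11]. The discretized one-step method is Le Cam's, and the notion of optimality is that of Hájek [15] and Koshevnik and Levit [20]. The new ingredients are the finite-sample symmetry (Lemma 3.1) and the proof that it exhausts the model (Proposition 3.1).

## 2. Model and preliminary considerations

We observe $Z_i=(w_i,Y_i)$, where
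$$
Y_i=x_i^\top\beta+e_i,\qquad w_i=x_i+v_i,\qquad i=1,\dots,n, \tag{2.1}
$$
with $\beta\in\mathbb R^p$ and $n\ge4$. The errors are not centred, so $e_i$ absorbs the intercept and any additive error in the response.

For four numbers or vectors $z_1,\dots,z_4$, put
$$
\begin{aligned}
z^{(0)}&=z_1+z_2+z_3+z_4, & z^{(1)}&=z_1+z_2-z_3-z_4,\\
z^{(2)}&=z_1-z_2+z_3-z_4, & z^{(3)}&=z_1-z_2-z_3+z_4.
\end{aligned}
$$
From four observations we form
$$
T=\big(w^{(0)},Y^{(0)},w^{(1)},Y^{(2)}\big)\in\mathbb R^{2p+2},\qquad R(b)=Y^{(3)}-b^\top w^{(3)}. \tag{2.2}
$$
We shall see that $R(\beta)$ is symmetric about zero given $T$. Thus $T$ acts as an instrument built from the sample itself.

Split the sample into $N=\lfloor n/4\rfloor$ disjoint quadruples, with values $T_j$ and $R_j(b)$. Define
$$
S_n(b)=N^{-1/2}\sup_{t,r}\Big|\sum_{j=1}^N\operatorname{sign}R_j(b)\;\mathbb I\{T_j\le t,\ |R_j(b)|\le r\}\Big|, \tag{2.3}
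$$
where $T_j\le t$ is meant coordinatewise. This statistic depends only on signs and coordinatewise ranks. Let $s_n(b)$ be the lower $(1-\alpha)$-quantile of the $2^N$ values obtained by changing the signs of the $R_j(b)$ in all possible ways. The confidence region and the R-estimator are
$$
\mathcal B_n=\{b:S_n(b)\le s_n(b)\},\qquad \tilde\beta_n\in\arg\min_{b\in\mathbb R^p}S_n(b).
$$

Write $\varphi_\mu(s)=\int e^{is^\top z}\mu(dz)$ for the Fourier transform of a measure $\mu$. We use the following conditions.

**(V.1)** The $v_i$ are i.i.d. with law $G$, and the $e_i$ are i.i.d. with law $F$. The three arrays $(x_i)$, $(v_i)$, $(e_i)$ are independent.

**(X.1)** The $x_i$ are i.i.d. with law $H$, and $\int|x|^2dH<\infty$.

**(C.1)** For every $s\in\mathbb R^p$, none of the functions $\varphi_H(s+t\beta)$, $\varphi_G(s+t\beta)$, $\varphi_F(t)$ of $t$ vanishes on an interval.

**(X.2)** Let $\kappa=\nabla\varphi_H/\varphi_H$. There is no $\delta\ne0$ for which $\delta^\top\{\kappa(s+t\beta)-\kappa(s)\}$, where defined, depends on $t$ only.

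For $p=1$, (X.2) is exactly Reiersøl's condition: $\beta\neq0$, and $H$ is neither normal nor degenerate. Section 4 gives simple sufficient conditions for (C.1) and (X.2).

Under (V.1) and (X.1) the parameter is $\theta=(\beta,H,G,F)$, and $P=P_\theta$ is the law of $Z_1$. Convergence $\theta_n\to\theta$ means that $\beta_n\to\beta$, that the three laws converge weakly, and that $\int|x|^2dH_n\to\int|x|^2dH$. Conditions (C.1) and (X.2) will be required only of the limit $\theta$.

To define the efficiency bound, let $\mathbb L$ be the real $L^2$ space of the standard normal law of $(\omega,\sigma)\in\mathbb R^{2p+2}\times\mathbb R$. Define $\psi(t,r)\in\mathbb L$ by
$$
\psi(t,r)(\omega,\sigma)=(\cos\omega^\top t+\sin\omega^\top t)\sin\sigma r .
$$
The norms of $\psi$, $\partial_r\psi$ and $\partial_r^2\psi$ are at most $1$, $1$ and $\sqrt3$. Put
$$
\bar\psi(z)=\sum_{i=1}^4\mathbb E\big[\psi(T,R(\beta))\mid Z_i=z\big],\qquad 
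\Sigma=\mathbb E\big[\bar\psi(Z_1)\otimes\bar\psi(Z_1)\big],
$$
and define $\Gamma:\mathbb R^p\to\mathbb L$ by $\Gamma u=\mathbb E[\partial_r\psi(T,R(\beta))\,u^\top x^{(3)}]$.

Under (C.1) and (X.2), $\Gamma$ is injective (Lemma 3.2). For $a>0$ the matrix $J_a=\Gamma^*(\Sigma+a)^{-1}\Gamma$ is then invertible, and $c^\top J_a^{-1}c$ is the minimum of $\langle\lambda,(\Sigma+a)\lambda\rangle$ subject to $\Gamma^*\lambda=c$. Hence $J_a^{-1}$ decreases, as $a\downarrow0$, to a matrix $V(\theta)$ satisfying
$$
c^\top V(\theta)c=\inf\{\langle\lambda,\Sigma\lambda\rangle:\lambda\in\mathbb L,\ \Gamma^*\lambda=c\}. \tag{2.4}
$$

The efficient estimator is a one-step correction of the R-estimator. Let $\bar\beta_n$ be $\tilde\beta_n$ rounded to the grid $n^{-1/2}\mathbb Z^p$. Let $U_n(b)$ be the average of $\psi(T,R(b))$ over all ordered quadruples of distinct observations. Let $\hat\psi_i$ be four times the average of $\psi(T,R(\bar\beta_n))$ over the ordered quadruples containing $Z_i$. With $\mathbf e_j$ the coordinate vectors, set
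$$
\hat\Gamma\mathbf e_j=n^{1/4}\big\{U_n(\bar\beta_n)-U_n(\bar\beta_n+n^{-1/4}\mathbf e_j)\big\},\qquad
\hat\Sigma=\frac1n\sum_i\hat\psi_i\otimes\hat\psi_i,
$$
$$
\hat a=\Big(n^{-1/8}+\frac1n\sum_i\mathbb I\{|w_i|>n^{1/8}\}\Big)^{1/8},\qquad \hat J=\hat\Gamma^*(\hat\Sigma+\hat a)^{-1}\hat\Gamma,
$$
and
$$
\hat\beta_n=\bar\beta_n+\hat J^{-1}\hat\Gamma^*(\hat\Sigma+\hat a)^{-1}U_n(\bar\beta_n). \tag{2.5}
$$
If $\hat J$ is singular, put $\hat\beta_n=\bar\beta_n$.

**Theorem 2.1.** *Under (V.1) alone, for deterministic or random regressors and for all $n$, $\beta$, $G$, $F$,*
$$
\mathbb P(\beta\in\mathcal B_n)\ge1-\alpha .
$$

**Theorem 2.2.** *Assume (V.1) and (X.1), and let $\theta$ satisfy (C.1) and (X.2). Under any sequence $\theta_n\to\theta$,*
$$
\sup_{b\in\mathcal B_n}|b-\beta_n|=O_p(n^{-1/2}),\qquad \tilde\beta_n-\beta_n=O_p(n^{-1/2}).
$$

**Theorem 2.3.** *Under the conditions of Theorem 2.2, when the parameter is $\theta$,*
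$$
n^{1/2}(\hat\beta_n-\beta)\xrightarrow{\mathcal D}\mathcal N_p(0,V(\theta)),\qquad \hat J^{-1}\xrightarrow{p}V(\theta).
$$
*Under any sequence $\theta_n\to\theta$, the sequence $n^{1/2}(\hat\beta_n-\beta_n)$ is tight, and each of its limit laws is $\mathcal N_p(0,V')$ with $V'\le V(\theta)$.*

A *loss* is a bounded continuous function $L:\mathbb R^p\to[0,\infty)$ with convex symmetric sublevel sets. Let $\xi\sim\mathcal N_p(0,I)$.

**Theorem 2.4.** *Assume (V.1) and (X.1), and let $\theta$ satisfy (C.1) with $\beta\ne0$. Let $\beta_n^\dagger$ be any sequence of estimators.*

*(i) If (X.2) holds, there is for every loss $L$ a sequence $\theta_n\to\theta$ such that*
$$
\liminf_n\mathbb E_{\theta_n}L\big(n^{1/2}(\beta_n^\dagger-\beta_n)\big)\ge\mathbb EL\big(V(\theta)^{1/2}\xi\big).
$$

*(ii) If (X.2) fails, there is a sequence $\theta_n\to\theta$ under which $n^{1/2}|\beta_n^\dagger-\beta_n|\to\infty$ in probability.*

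*If $G$ and $F$ have densities, the three laws in $\theta_n$ can be taken to converge in total variation.*

**Corollary 2.1.** *Under the conditions of Theorem 2.2, let $\Theta_n$ be balls about $\theta$, in a metric for the above convergence, whose radii tend to zero sufficiently slowly. Then*
$$
\lim_n\ \inf_{\beta_n^\dagger}\ \sup_{\theta'\in\Theta_n}\mathbb E_{\theta'}L\big(n^{1/2}(\beta^\dagger_n-\beta')\big)=\mathbb EL\big(V(\theta)^{1/2}\xi\big),
$$
*and $\hat\beta_n$ attains this limit.*

The lower bound comes from smooth parametric submodels that lie arbitrarily close to $\theta$. They need not pass through $\theta$, and we do not claim that the tangent-space bound at that single point always equals $V(\theta)$. Wherever it is smaller, Theorem 2.4 shows that no estimator attains it locally uniformly.

The value $\beta=0$, to which the slopes in [17] converge, is covered by Theorem 2.1 only. It is not identified, because $(0,H,G,F)$ and $(b,\delta_0,H*G,F)$ give the same observations for every $b$.

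## 3. Proofs of Theorems 2.1–2.4

The argument has six steps:

1. The symmetry of $R(\beta)$, and the identification of $\beta$ by it.
2. The size of the rank confidence region.
3. The asymptotic representation of $\hat\beta_n$.
4. The solution of the linearized symmetry equation.
5. The representation of that solution by perturbations of $H$, $G$ and $F$.
6. The construction of least favourable submodels from these perturbations.

We write $\lesssim$ for inequality up to a constant factor. When $\theta_n\to\theta$, Skorokhod's theorem lets us realize the latent variables so that they converge almost surely, and the regressors also in $L^2$. In particular, $\Gamma$ and $\Sigma$ are norm continuous in $\theta$.

### 3.1. Symmetry of the residual contrast

Put $R_0(b)=e^{(3)}-b^\top v^{(3)}$, so that $R(b)=R_0(b)+(\beta-b)^\top x^{(3)}$.

**Lemma 3.1.** *Under (V.1), for every $b$, the vectors $(T,R_0(b))$ and $(T,-R_0(b))$ have the same conditional law given the regressors.*

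*Proof.* Make the interchanges
$$
v_1\leftrightarrow v_2,\quad v_3\leftrightarrow v_4,\qquad e_1\leftrightarrow e_3,\quad e_2\leftrightarrow e_4 .
$$
They preserve the conditional law of the errors. They fix $v^{(0)},v^{(1)},e^{(0)},e^{(2)}$, and hence $T$. They change the signs of $v^{(3)}$ and $e^{(3)}$. ∎

*Proof of Theorem 2.1.* Given the regressors, the quadruples are independent, and $R_j(\beta)=R_{0j}(\beta)$. The law of $(T_j,R_j(\beta))_{j\le N}$ is therefore invariant under all $2^N$ sign changes. The value $s_n(\beta)$ is unchanged by them, and at most a fraction $\alpha$ of them give a statistic exceeding it. Averaging over the sign changes proves the claim. ∎

Let $\chi(t,r)$ be odd in $r$, with $\chi$ and $\partial_r\chi$ bounded and continuous. Lemma 3.1 gives $\mathbb E\chi(T,R_0(b))=0$. Subtracting this and writing $\delta=\beta-b$, we obtain
$$
\mathbb E\chi(T,R(b))=\mathbb E\Big[\delta^\top x^{(3)}\int_0^1\partial_r\chi\big(T,R(b)-y\,\delta^\top x^{(3)}\big)\,dy\Big]. \tag{3.1}
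$$
The unbounded factor involves only the regressors. This is why no error moments are needed.

The expectations of $\psi$ and $\partial_r\psi$ used below are continuous in $(\omega,\sigma)$. By comparing $\omega$ with $-\omega$, an identity between them in $\mathbb L$ is equivalent to the same identity for all the complex kernels $e^{i\omega^\top t}\sin\sigma r$.

**Lemma 3.2.** *Assume (V.1), (X.1) and (C.1). Then $\Gamma$ is injective if and only if (X.2) holds. In that case, $b_0Y^{(3)}-b^\top w^{(3)}$ is conditionally symmetric about zero given $T$ only if $b=b_0\beta$.*

*Proof.* Put $\delta=b_0\beta-b$ and $\omega=(s,t,h,\tau)$. The characteristic function of $(T,b_0Y^{(3)}-b^\top w^{(3)})$ at $(\omega,\sigma)$ is $\Phi_x\Phi_e$, where
$$
\Phi_x=\prod\varphi_H(s+t\beta+\epsilon_1h+\epsilon_2\tau\beta+\epsilon_1\epsilon_2\sigma\delta),
$$
$$
\Phi_e=\prod\varphi_G(s+\epsilon_1h-\epsilon_1\epsilon_2\sigma b)\,\varphi_F(t+\epsilon_2\tau+\epsilon_1\epsilon_2\sigma b_0).
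$$
The products run over $\epsilon_1,\epsilon_2=\pm1$. The function $\Phi_e$ is even in $\sigma$, and by (C.1) it is nonzero on a dense set.

Let $\Phi'_\delta(\omega)$ be the derivative of $\Phi_x$ in $\sigma$ at zero. On the dense set where $\Phi_x(\omega,0)\ne0$,
$$
\Phi'_\delta(\omega)=\Phi_x(\omega,0)\sum\epsilon_1\epsilon_2\,\delta^\top\kappa(s+t\beta+\epsilon_1h+\epsilon_2\tau\beta).
$$
So (X.2) says exactly that $\Phi'_\delta\equiv0$ implies $\delta=0$.

For the complex kernel, $\Gamma\delta$ equals $-i\sigma\Phi'_\delta\Phi_e$, with $\Phi_e$ taken at $(b_0,b)=(1,\beta)$. This proves the first assertion. Conditional symmetry forces $\Phi_x$ to be even in $\sigma$, hence $\Phi'_\delta\equiv0$. This proves the second. ∎

### 3.2. Size of the rank confidence region

*Proof of Theorem 2.2.* Put
$$
d(b,\theta)=\sup_{t,r}\big|\mathbb E_\theta[\operatorname{sign}R(b)\,\mathbb I\{T\le t,|R(b)|\le r\}]\big|.
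$$
The sets $\{T\le t,\ 0<\pm R(b)\le r\}$ are intersections of $2p+4$ half-spaces, so they form a Vapnik–Chervonenkis class. For such a class, the suprema of the empirical process and of the Rademacher process have expectations bounded in terms of the VC dimension alone [29, Sections 2.6 and 2.14]. Thus $s_n(b)$ is bounded by a constant depending only on $p$ and $\alpha$, and
$$
\sup_b|S_n(b)-N^{1/2}d(b,\theta_n)|=O_p(1).
$$
In particular, $S_n(\tilde\beta_n)\le S_n(\beta_n)=O_p(1)$. It remains to show that, for some $c>0$ and all large $n$,
$$
d(b,\theta_n)\ge c\min(1,|b-\beta_n|)\qquad\text{for all }b. \tag{3.2}
$$

Let $\chi\in C_c^\infty$ be odd in $r$. Write $\chi(t,r)=\operatorname{sign}(r)\chi(t,|r|)$, and express $\chi(t,|r|)$ as the integral of its full mixed derivative over an orthant. This gives
$$
|\mathbb E_{\theta_n}\chi(T,\lambda R(b))|\le c_\chi\, d(b,\theta_n)\qquad\text{for all }\lambda>0. \tag{3.3}
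$$
If (3.2) fails, then along a subsequence there are $b_n\ne\beta_n$ with $d(b_n,\theta_n)=o(\min(1,|b_n-\beta_n|))$. Passing to a further subsequence leaves two cases.

Suppose first that $b_n\to\beta$ and $(\beta_n-b_n)/|\beta_n-b_n|\to u$. By (3.1) and (3.3), $\mathbb E_\theta[\partial_r\chi(T,R(\beta))u^\top x^{(3)}]=0$ for every such $\chi$. Take $\chi$ to be $\psi(\cdot,\cdot)(\omega,\sigma)$ times an expanding even cutoff. Dominated convergence gives $\Gamma u=0$, contrary to Lemma 3.2.

Otherwise $(1,b_n)/|(1,b_n)|\to(b_0,b)$ with $b\ne b_0\beta$. Then (3.3) gives $\mathbb E_\theta\chi(T,b_0Y^{(3)}-b^\top w^{(3)})=0$ for every such $\chi$. This also contradicts Lemma 3.2. ∎

### 3.3. Asymptotic representation of $\hat\beta_n$

*Proof of Theorem 2.3.* We work under $\theta_n\to\theta$, with $\Gamma$, $\Sigma$, $\bar\psi$ and $J_a$ evaluated at $\theta_n$. By Theorem 2.2, with probability arbitrarily close to one, $\bar\beta_n$ is one of boundedly many grid points within $O(n^{-1/2})$ of $\beta_n$. It therefore suffices to prove representation (3.6) below with $\bar\beta_n$ replaced by a deterministic sequence $b_n=\beta_n+O(n^{-1/2})$.

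Put $\rho=n^{-1/8}+\mathbb P(|w_1|>n^{1/8})$ and $a=\rho^{1/8}$. By tightness, $\rho\to0$. Since $\hat a^8-\rho=O_p(n^{-1/2})$ and $\rho\ge n^{-1/8}$, we have $\hat a-a=O_p(\rho^{1/2})$.

For $b=\beta_n+O(n^{-1/4})$, we have $\mathbb E\min(1,|b-\beta_n|^2|w^{(3)}|^2)\lesssim\rho$. The bounds on the derivatives of $\psi$, identity (3.1) and the Cauchy–Schwarz inequality give
$$
\mathbb E\|\psi(T,R(b))-\psi(T,R(\beta_n))\|^2\lesssim\rho,\qquad
\|\mathbb EU_n(b)-\Gamma(\beta_n-b)\|\lesssim\rho^{1/2}|b-\beta_n|. \tag{3.4}
$$
A U-statistic of fixed order with kernel $k$ has variance $O(n^{-1}\mathbb E\|k\|^2)$. Its mean squared distance from its Hájek projection is $O(n^{-2}\mathbb E\|k\|^2)$. These facts [28, Chapter 12] extend to $\mathbb L$ by summing over an orthonormal basis. Hence
$$
U_n(b)=\frac1n\sum_i\bar\psi(Z_i)+\Gamma(\beta_n-b)+O_p\big(\rho^{1/2}(n^{-1/2}+|b-\beta_n|)\big). \tag{3.5}
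$$
It follows that $\hat\Gamma-\Gamma=O_p(\rho^{1/2})$. Conditioning on $Z_i$ and using (3.4) gives $\mathbb E\|\hat\psi_i-\bar\psi(Z_i)\|^2\lesssim\rho$. So $\hat\Sigma-\Sigma=O_p(\rho^{1/2})$ in operator norm.

Let $K_a=J_a^{-1}\Gamma^*(\Sigma+a)^{-1}$. Since $\|\Sigma\|\le16$ and $a\le2$, we have $J_a\ge\Gamma^*\Gamma/18$. Thus $J_a^{-1}$ is bounded and $\|K_a\|\lesssim a^{-1}$. By the resolvent identity, $\hat J^{-1}-J_a^{-1}=O_p(\rho^{1/2}a^{-2})$. The operator applied to $U_n$ in (2.5) then differs from $K_a$ by $O_p(\rho^{1/2}a^{-3})=o_p(1)$. Since $K_a\Gamma=I$, (3.5) yields
$$
n^{1/2}(\hat\beta_n-\beta_n)=n^{-1/2}\sum_{i=1}^nK_a\bar\psi(Z_i)+o_p(1). \tag{3.6}
$$

The vectors $K_a\bar\psi(Z_i)$ are centred and bounded by $O(n^{1/64})$. For every fixed $a_0>0$ and large $n$, their covariance satisfies
$$
K_a\Sigma K_a^*\le J_a^{-1}(\theta_n)\le J_{a_0}^{-1}(\theta_n)\longrightarrow J_{a_0}^{-1}(\theta).
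$$
Lindeberg's theorem, followed by $a_0\downarrow0$, proves the assertion about sequences. If $\theta_n\equiv\theta$, then (2.4) also gives $K_a\Sigma K_a^*\ge V(\theta)$. So this covariance and $J_a^{-1}$ both converge to $V(\theta)$. ∎

### 3.4. The linearized symmetry equation

From now on, $\beta\ne0$ and (C.1) holds. The characteristic function of $P$ is
$$
\varphi(s,t)=\varphi_H(s+t\beta)\varphi_G(s)\varphi_F(t).
$$
Let $\Omega,\Omega_H,\Omega_G,\Omega_F$ be the open dense sets where $\varphi,\varphi_H,\varphi_G,\varphi_F$ do not vanish. Write $\Delta_hf=f(\cdot+h)-f$.

For an open set $O$, let $\mathcal A(O)$ be the set of functions that agree, near each point of $O$, with the Fourier transform of a finite complex measure. It is an algebra, it contains $C^\infty(O)$, and it is preserved by affine substitutions. By Wiener's lemma, it contains the reciprocal of each of its nonvanishing elements [25]. By a partition of unity, an element of $\mathcal A(\mathbb R^d)$ agrees with a single Fourier transform on any given compact set.

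**Lemma 3.3.** *Let $D\in\mathcal A(\mathbb R^{p+1})$, and put $f=D/\varphi$ on $\Omega$. Suppose that*
$$
\Delta_{(h,0)}\Delta_{(0,\tau)}\Delta_{(-\sigma\beta,\sigma)}f=0 \tag{3.7}
$$
*whenever the eight points involved lie in $\Omega$. Then there are $\tilde A,\tilde B\in\mathcal A(\mathbb R^p)$ and $\tilde C\in\mathcal A(\mathbb R)$ such that*
$$
D(s,t)=\tilde A(s+t\beta)\varphi_G(s)\varphi_F(t)+\varphi_H(s+t\beta)\big\{\tilde B(s)\varphi_F(t)+\varphi_G(s)\tilde C(t)\big\}. \tag{3.8}
$$

*Proof.* We first write $f=A(s+t\beta)+B(s)+C(t)$ on $\Omega$, and then deal with the zeros of $\varphi$.

*(a) The function $C$ near zero.* Call $t,\ t+\tau,\ t+\sigma,\ t+\tau+\sigma$ the nodes of $(t,\tau,\sigma)$. If the nodes lie in $\Omega_F$, then
$$
\Lambda(t,\tau,\sigma)=\Delta_{(0,\tau)}\Delta_{(-\sigma\beta,\sigma)}f(s,t)
$$
is defined for an open dense set of $s$. By (3.7) it does not depend on $s$. Thus $\Lambda$ belongs to $\mathcal A$ on its domain. Whenever the terms are defined, it satisfies
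$$
\begin{aligned}
\Lambda(t,\tau+\tau',\sigma)&=\Lambda(t,\tau,\sigma)+\Lambda(t+\tau,\tau',\sigma),\\
\Lambda(t,\tau,\sigma+\sigma')&=\Lambda(t,\tau,\sigma)+\Lambda(t+\sigma,\tau,\sigma').
\end{aligned} \tag{3.9}
$$

On a small box about the origin, (3.7) shows that the distribution $\partial_t(\partial_t-\beta^\top\nabla_s)f$ does not depend on $s$. It therefore equals $C_0''(t)$ for a distribution $C_0$. Integrating twice gives $\Lambda(\cdot,\tau,\sigma)=\Delta_\tau\Delta_\sigma C_0$ for small arguments.

Average this identity over $\tau$ and $\sigma$, using a smooth symmetric density $k$ of small support. It follows that $C_0-2k*C_0+k*k*C_0$ belongs to $\mathcal A$ near zero. The convolutions are smooth, so $C_0$ belongs to $\mathcal A$ near zero. Fix $\eta>0$ so small that $\Lambda=\Delta_\tau\Delta_\sigma C_0$ whenever the nodes lie in $[0,2\eta]$.

*(b) Extension of $C$ to $\Omega_F$.* Put $C=C_0$ on $(0,\eta)$, and extend it in both directions by
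$$
C(t+\eta)-C(t)=C_0(\eta)-C_0(0)+\Lambda(0,t,\eta).
$$
Each value needs finitely many steps. So this defines $C\in\mathcal A(O)$ on an open dense set $O\subset\Omega_F$, and $C=C_0$ on $O\cap(0,2\eta)$.

Let $\Xi=\Lambda-\Delta_\tau\Delta_\sigma C$, which also satisfies (3.9). Consider triples with nodes in the residual set $O_0=\{t:t+\eta\mathbb Z\subset O\}$. The first identity in (3.9) and the definition of $C$ give $\Xi(t,\tau,\eta)=0$. The second identity, applied to $\sigma+\eta$ and to $\eta+\sigma$, then shows that $\Xi$ has period $\eta$ in $\sigma$ and in $t$.

We may thus move $t$ and $t+\sigma$ into $(0,\eta)$. If $0<\tau<\eta$, all nodes then lie in $(0,2\eta)$, so $\Xi=0$. A general $\tau$ is reached through (3.9) by steps shorter than $\eta$, with intermediate nodes chosen in $O_0$ by Baire's theorem. By continuity, $\Xi=0$ for all triples with nodes in $O$.

Given $t_0\in\Omega_F$, choose $\tau,\sigma$ so that the other three nodes of $(t_0,\tau,\sigma)$ lie in $O$. The formula
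$$
C(t)=\Lambda(t,\tau,\sigma)+C(t+\tau)+C(t+\sigma)-C(t+\tau+\sigma)
$$
extends $C$ to a neighbourhood of $t_0$. These extensions agree because $O$ is dense. Hence $C\in\mathcal A(\Omega_F)$, and $f_0(s,t)=f(s,t)-C(t)$ satisfies
$$
\Delta_{(0,\tau)}\Delta_{(-\sigma\beta,\sigma)}f_0=0 \tag{3.10}
$$
whenever the four points lie in $\Omega$.

*(c) The functions $A$ and $B$.* For $z$ and $z'=z+\tau\beta$ in $\Omega_H$, put
$$
a(z,z')=f_0(z-t\beta,t+\tau)-f_0(z-t\beta,t).
$$
By (C.1), this is defined for an open dense set of $t$. By (3.10), it does not depend on $t$. Consequently $a(z,z')+a(z',z'')=a(z,z'')$.

Let $q$ be the projection of $z$ on $\beta^\perp$. By (C.1), there are a smooth locally finite partition of unity $(\chi_j)$ on $\beta^\perp$ and numbers $r_j$ such that $q+r_j\beta\in\Omega_H$ for $q\in\operatorname{supp}\chi_j$. Define
$$
A(z)=\sum_j\chi_j(q)\,a(q+r_j\beta,z).
$$
Locally, each term can be computed with a fixed $t$, so $A\in\mathcal A(\Omega_H)$. Also $A(z')-A(z)=a(z,z')$. Hence $f_0(s,t)-A(s+t\beta)$ does not depend on $t$, and it defines $B\in\mathcal A(\Omega_G)$.

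*(d) The zeros.* Put $\tilde A=\varphi_HA$, $\tilde B=\varphi_GB$ and $\tilde C=\varphi_FC$. Given any $z_0$, use (C.1) to choose $t_0\in\Omega_F$ with $z_0-t_0\beta\in\Omega_G$. For $z\in\Omega_H$ near $z_0$,
$$
\tilde A(z)=\frac{D(z-t_0\beta,t_0)}{\varphi_G(z-t_0\beta)\varphi_F(t_0)}-\varphi_H(z)\{B(z-t_0\beta)+C(t_0)\}.
$$
The right side belongs to $\mathcal A$ on a full neighbourhood of $z_0$. So $\tilde A$ extends to an element of $\mathcal A(\mathbb R^p)$. The same argument extends $\tilde B$ and $\tilde C$, each time at a point where the other two characteristic functions are nonzero. Identity (3.8) holds on $\Omega$, and hence everywhere. ∎

### 3.5. Perturbations of the three distributions

Let $[\mu_1,\mu_2,\mu_3]$ be the image of $\mu_1\otimes\mu_2\otimes\mu_3$ under $(x,v,e)\mapsto(x+v,\beta^\top x+e)$. Thus $P=[H,G,F]$. We identify integrable functions with measures.

For a finite positive measure $Q$, put $\|\mu\|_Q^2=\int|d\mu/dQ|^2dQ$, with value $\infty$ unless $\mu\ll Q$. The Cauchy–Schwarz inequality gives three facts:

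- Taking images of $\mu$ and $Q$ under the same map does not increase the norm.
- $\|\mu*\nu\|^2_{Q*|\nu|}$ is at most $\|\mu\|_Q^2$ times the total mass of $|\nu|$.
- $\|\mu\|_Q^2$ is jointly convex in $(\mu,Q)$.

Call a positive function *moderate* if its logarithm is Lipschitz. This property is preserved by finite sums, and by convolution of an integrable moderate function with a nonzero finite positive measure.

For $u\in\mathbb R^p$, the derivative of $\varphi$ with respect to the slope in direction $u$ is
$$
\dot\varphi_u(s,t)=t\,u^\top\nabla\varphi_H(s+t\beta)\,\varphi_G(s)\varphi_F(t).
$$

**Lemma 3.4.** *Let $\ell\in L^2(P)$ satisfy $\mathbb E\ell=0$ and $\mathbb E[\bar\psi\ell]=\Gamma u$. For every compact $K\subset\mathbb R^{p+1}$, there are finite signed measures $\mu_1,\mu_2,\mu_3$ of total mass zero such that*
$$
\dot\varphi_u-\varphi_{\ell P}=\varphi_{[\mu_1,G,F]}+\varphi_{[H,\mu_2,F]}+\varphi_{[H,G,\mu_3]}\qquad\text{on }K. \tag{3.11}
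$$
*Moreover, $\|\mu_1\|_{H*m}<\infty$ for a function $m(x)=g_1(x)f_1(\beta^\top x)$ with $g_1$ and $f_1$ integrable and moderate.*

*Proof.* Put $D=\dot\varphi_u-\varphi_{\ell P}$, which lies in $\mathcal A(\mathbb R^{p+1})$. Consider the eight points
$$
\zeta_\epsilon=(s,t)+\epsilon_1(h,0)+\epsilon_2(0,\tau)+\epsilon_3(-\sigma\beta,\sigma),\qquad\epsilon\in\{\pm1\}^3.
$$
For four independent observations from any law $Q$, and $\omega=(s,t,h,\tau)$,
$$
2i\,\mathbb E_Q\big[e^{i\omega^\top T}\sin\sigma R(\beta)\big]=\prod_{\epsilon_1\epsilon_2\epsilon_3=1}\varphi_Q(\zeta_\epsilon)-\prod_{\epsilon_1\epsilon_2\epsilon_3=-1}\varphi_Q(\zeta_\epsilon). \tag{3.12}
$$
The identity also holds for signed measures $Q$.

Differentiate (3.12) at $y=0$ along two paths. The first is $Q=P_{(\beta+yu,H,G,F)}$, and the second is $Q=(1+y\ell)P$. By (3.1), the first derivative of the expectation is the complex form of $\Gamma u$. The second is the complex form of $\mathbb E[\bar\psi\ell]$. So the two derivatives coincide.

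At $Q=P$ the two products in (3.12) are equal, by Lemma 3.1. If all $\zeta_\epsilon$ lie in $\Omega$, dividing by their common value gives
$$
\sum_\epsilon\epsilon_1\epsilon_2\epsilon_3\,(D/\varphi)(\zeta_\epsilon)=0.
$$
This is (3.7), so Lemma 3.3 gives (3.8).

Since $D(-\zeta)=\overline{D(\zeta)}$, we may symmetrize $\tilde A,\tilde B,\tilde C$ to have the same property. Since $D(0)=0$, their values at zero sum to zero. Subtracting $\tilde A(0)\varphi_H$, $\tilde B(0)\varphi_G$ and $\tilde C(0)\varphi_F$ from them preserves (3.8) and makes all three vanish at zero. Choose real measures $\mu_2,\mu_3$ whose transforms equal $\tilde B,\tilde C$ on sufficiently large balls.

It remains to construct $\mu_1$ with the stated bound. Call a complex measure *tame* if it has finite norm with respect to $[H,G_1,F_1]$ for some finite positive $G_1,F_1$. Tame measures form a vector space, which is closed under convolution with product measures.

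Fix $z_0$, and choose $(s_0,t_0)\in\Omega_G\times\Omega_F$ with $s_0+t_0\beta=z_0$. Near $(s_0,t_0)$,
$$
\tilde A(s+t\beta)=t\,u^\top\nabla\varphi_H(s+t\beta)-\frac{\varphi_{\ell P}(s,t)}{\varphi_G(s)\varphi_F(t)}-\varphi_H(s+t\beta)\Big\{\frac{\tilde B(s)}{\varphi_G(s)}+\frac{\tilde C(t)}{\varphi_F(t)}\Big\}.
$$
Each term on the right agrees locally with the transform of a tame measure. For the first term this follows from (X.1). For the others it follows from $\ell\in L^2(P)$ and Wiener's lemma.

Multiply by $\chi(s+t\beta)\chi_0(t)$, where $\chi$ and $\chi_0\ne0$ are smooth and supported sufficiently near $z_0$ and $t_0$. This amounts to convolution with a Schwartz function, which is bounded by a multiple of $(1+|w|)^{-p-1}(1+|y|)^{-2}$. The resulting measure is therefore tame, with $G_1,F_1$ having moderate densities $g_1,f_1$.

That measure has density $\nu(w)k(y-\beta^\top w)$, where $\varphi_\nu=\chi\tilde A$ and $\varphi_k=\chi_0$. Since $f_1$ is moderate, the density of $[H,G_1,F_1]$ satisfies
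$$
\int g_1(w-x)f_1(y-\beta^\top x)H(dx)\le e^{c|y-\beta^\top w|}(H*m)(w).
$$
Tameness now gives
$$
\int\frac{|\nu(w)|^2}{(H*m)(w)}\,dw\cdot\int|k(y)|^2e^{-c|y|}dy<\infty,
$$
so $\|\nu\|_{H*m}<\infty$.

Finally, let $\chi$ run through a finite partition of unity on a large ball. Take $\mu_1$ to be the real part of the sum of the corresponding $\nu$, and replace $g_1$ and $f_1$ by their sums. ∎

### 3.6. Least favourable submodels

The measures in Lemma 3.4 need not be absolutely continuous with respect to $H,G,F$. We turn them into scores by adding small independent noises to $v$ and $e$. The noises are chosen to dominate these measures, and adding noise cannot increase the norm of $\ell P$.

**Proposition 3.1.** *Let $W$ be a $p\times p$ matrix such that*
$$
|W^\top\Gamma^*\lambda|^2\le\langle\lambda,\Sigma\lambda\rangle\qquad\text{for all }\lambda\in\mathbb L. \tag{3.13}
$$
*For every $\varepsilon>0$, every neighbourhood of $\theta$ contains a submodel $(\theta_\gamma)$, indexed by $\gamma$ near $0\in\mathbb R^p$, with slope $\beta+W\gamma$. It is differentiable in quadratic mean at $\gamma=0$, with Fisher information at most $(1+\varepsilon)I$. If $G$ and $F$ have densities, its three laws can also be taken arbitrarily close to $H,G,F$ in total variation.*

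*Proof.* By (3.13), the map $\langle\lambda,\bar\psi\rangle\mapsto W^\top\Gamma^*\lambda$ is a contraction from a space of centred elements of $L^2(P)$ to $\mathbb R^p$. Riesz's theorem gives an $\mathbb R^p$-valued function $\ell$ with
$$
\mathbb E\ell=0,\qquad\mathbb E\ell\ell^\top\le I,\qquad\mathbb E[\bar\psi\ell^\top]=\Gamma W.
$$

*(a) Adding noise.* Let $k$ be the convolution of a Fejér density and a Laplace density, rescaled to be concentrated near zero. It is moderate, and $\varphi_k$ has compact support. Apply Lemma 3.4 to each coordinate of $\ell$ and the corresponding column of $W$, with $K=(\operatorname{supp}\varphi_k)^{p+1}$. This gives $\mathbb R^p$-valued measures $\mu_1,\mu_2,\mu_3$ and, after summing, common functions $g_1,f_1,m$.

Let $G_2$ and $F_2$ be the probability measures proportional to $|\mu_2|+g_1$ and $|\mu_3|+f_1$. For small $q>0$, put
$$
N_G=k^{\otimes p}*\sum_{j\ge0}(1-q)q^jG_2^{*j},\qquad N_F=k*\sum_{j\ge0}(1-q)q^jF_2^{*j},
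$$
and
$$
G^\circ=G*N_G,\qquad F^\circ=F*N_F,\qquad P^\circ=[H,G^\circ,F^\circ].
$$
As $q$ and the scale of $k$ tend to zero, $N_G$ and $N_F$ tend weakly to $\delta_0$, whatever $G_2$ and $F_2$ are. So $G^\circ,F^\circ$ can be made as close to $G,F$ as desired, and close in total variation if $G,F$ have densities. Fix such a choice.

The laws $N_G,N_F$ have moderate densities, and so do $G^\circ,F^\circ$; call the latter $g^\circ,f^\circ$. Moderation gives $N_G\lesssim G*N_G=G^\circ$. The geometric series gives $G_2*N_G\le q^{-1}N_G$. The same holds for $F$. Therefore
$$
|\mu_2*N_G|\lesssim G^\circ,\quad|\mu_3*N_F|\lesssim F^\circ,\quad g_1*g^\circ\lesssim g^\circ,\quad f_1*f^\circ\lesssim f^\circ. \tag{3.14}
$$

For a probability measure $H'$ with finite second moment, define
$$
\Psi(H')=-[(W^\top x)H',G^\circ,(f^\circ)']-[H',\mu_2*N_G,F^\circ]-[H',G^\circ,\mu_3*N_F].
$$
By (3.14) and $|(f^\circ)'|\lesssim f^\circ$, this measure has finite norm with respect to $[H',G^\circ,F^\circ]$. The transform of $N_G\otimes N_F$ vanishes outside $K$. Comparing Fourier transforms by means of (3.11), we get
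$$
\Psi(H)-[\mu_1,G^\circ,F^\circ]=(\ell P)*(N_G\otimes N_F).
$$
Since $P^\circ=P*(N_G\otimes N_F)$, it follows that
$$
\big\|\gamma^\top\{\Psi(H)-[\mu_1,G^\circ,F^\circ]\}\big\|_{P^\circ}\le|\gamma|\qquad\text{for all }\gamma. \tag{3.15}
$$

*(b) Truncating $\mu_1$.* The logarithm of $z\mapsto f_1(z)f^\circ(y-z)$ has a Lipschitz constant independent of $y$. Its supremum is therefore at most a fixed multiple of its integral. By (3.14),
$$
\int m(x)g^\circ(w-x)f^\circ(y-\beta^\top x)\,dx\lesssim(g_1*g^\circ)(w)\,(f_1*f^\circ)(y)\lesssim g^\circ(w)f^\circ(y).
$$
Hence $[H*m,G^\circ,F^\circ]\lesssim P^\circ$.

Let $B_M=\{|x|\le M\}$ and $\mu_1^M=\mathbb I_{B_M}\mu_1-\mu_1(B_M)H$, which has total mass zero. Then
$$
\|[\mu_1-\mu_1^M,G^\circ,F^\circ]\|_{P^\circ}\lesssim\|\mathbb I_{B_M^c}\mu_1\|_{H*m}+|\mu_1(B_M)|\longrightarrow0\qquad(M\to\infty).
$$
Fix $M$ so that the squared norm in (3.15), with $\mu_1^M$ in place of $\mu_1$, is at most $(1+\varepsilon/2)|\gamma|^2$.

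*(c) The submodel.* Take a compactly supported probability measure $H_1$ with $\mathbb I_{B_M}|\mu_1|\lesssim H_1$. For small $\eta>0$, put $H^\circ=(1-\eta)H+\eta H_1$, and define
$$
\theta_\gamma=\big(\beta+W\gamma,\ \ H^\circ-(1-\eta)\gamma^\top\mu_1^M,\ \ G^\circ-\gamma^\top\mu_2*N_G,\ \ F^\circ-\gamma^\top\mu_3*N_F\big).
$$
The three perturbations have total mass zero and bounded densities $a_1,a_2,a_3$ with respect to $H^\circ,G^\circ,F^\circ$. So for small $\eta$ and $\gamma$, $\theta_\gamma$ is a parameter in the prescribed neighbourhood.

With $\beta_\gamma=\beta+W\gamma$, the density of $(x,v,Y)$ with respect to $H^\circ\otimes G^\circ\otimes dy$ is
$$
\{1-\gamma^\top a_1(x)\}\{1-\gamma^\top a_2(v)\}\{1-\gamma^\top a_3(y-\beta_\gamma^\top x)\}\,f^\circ(y-\beta_\gamma^\top x).
$$
Its square root is differentiable in $L^2$ at $\gamma=0$. Indeed, the $a_j$ are bounded, translation is continuous in $L^2$, $f^\circ$ has finite Fisher information, and $H^\circ$ has a finite second moment.

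Differentiability in quadratic mean passes to a statistic, and the new score is the conditional expectation of the old one [4, Appendix A.5]. The score of $(w,Y)$, multiplied by its law, is thus
$$
(1-\eta)\{\Psi(H)-[\mu_1^M,G^\circ,F^\circ]\}+\eta\Psi(H_1).
$$
That law is $(1-\eta)P^\circ+\eta[H_1,G^\circ,F^\circ]$. By joint convexity, the Fisher information is at most $(1+\varepsilon/2+c\eta)I$, where $c$ does not depend on $\eta$. Taking $\eta$ small completes the proof. ∎

*Proof of Theorem 2.4 and Corollary 2.1.* We use the local asymptotic minimax theorem [28, Theorem 8.11]. Suppose that a model is differentiable in quadratic mean at $\gamma=0$, with nonsingular information $\mathcal I$. The theorem implies that, for estimating $\beta+W\gamma$, the lower limit of the maximal risk over any neighbourhood of zero is at least $\mathbb EL(W\mathcal I^{-1/2}\xi)$.

In the submodel of Proposition 3.1, attach to each observation an independent normal vector whose mean is linear in $\gamma$. Choose it to bring the total information to exactly $(1+\varepsilon)I$. Estimators may ignore these vectors, so the bound for the enlarged experiment applies to the original one. Letting $\varepsilon\downarrow0$, we obtain
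$$
\liminf_n\ \inf_{\beta_n^\dagger}\ \sup_{\theta'\in\mathcal O}\mathbb E_{\theta'}L\big(n^{1/2}(\beta_n^\dagger-\beta')\big)\ge\mathbb EL(W\xi) \tag{3.16}
$$
for every neighbourhood $\mathcal O$ of $\theta$ and every $W$ satisfying (3.13). By a diagonal argument, (3.16) remains true if $\mathcal O$ shrinks to $\theta$ sufficiently slowly. If $G,F$ have densities, the neighbourhoods may also shrink in total variation.

Under (X.2), formula (2.4) with $c=\Gamma^*\lambda$ shows that $W=V(\theta)^{1/2}$ satisfies (3.13). This proves (i) and the lower bound in the corollary. The upper bound in the corollary follows from Theorem 2.3, applied to nearly worst points of $\Theta_n$, and Anderson's lemma [28, Lemma 8.5].

If (X.2) fails, Lemma 3.2 gives $\delta\ne0$ with $\Gamma\delta=0$. Then $W=c\,\delta\delta^\top$ satisfies (3.13) for every $c$. For $L(z)=\min(1,|z|/M)$, letting $c\to\infty$ shows that the left side of (3.16) equals one. Letting $M$ increase and $\mathcal O$ shrink sufficiently slowly proves (ii). ∎

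## 4. Illustration

### 4.1. Regression line

Let $p=1$ and $\beta\ne0$. If (X.2) fails, then $(\log\varphi_H)''$ is constant near zero, so $H$ is normal or degenerate. The converse is immediate.

Condition (C.1) holds for characteristic functions that have no zeros or are analytic. It also holds for laws on a half-line, whose characteristic functions are boundary values of analytic functions.

The results therefore cover all the one-regressor designs with random regressors simulated in [17]. Those designs have uniform regressors, uniform or normal measurement errors, and normal, logistic, Laplace, Pareto or Cauchy model errors. For example, with $\beta=2$ and with $x$ and $v$ uniform on $(-3,9)$, the Wilcoxon R-estimator is reported there to have bias close to $-1$ at every sample size considered. In the same design, $\mathcal B_n$ has guaranteed coverage and diameter $O_p(n^{-1/2})$, and $\hat\beta_n$ is locally asymptotically minimax.

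The oldest estimator in this model uses one consequence of Lemma 3.1. When third moments exist,
$$
\mathbb E\big[w^{(1)}Y^{(2)}R(b)\big]=4\operatorname{cum}(w_1,\,Y_1,\,Y_1-bw_1).
$$
Setting this to zero gives Geary's equation [14]. That equation carries no information when $H$ is symmetric, as it is in the designs above.

### 4.2. Several regressors

If (X.2) fails for a direction $\delta$, then $\delta^\top\nabla^2\log\varphi_H(s)\,\beta$ is constant near zero. Each of the following is therefore sufficient for (X.2):

- The third moments of $H$ are finite, and the matrix $\mathbb E[(\beta^\top\bar x)\,\bar x\bar x^\top]$ is nonsingular, where $\bar x=x-\mathbb Ex$.
- The coordinates of $x$ are independent, none is normal or degenerate, and no coordinate of $\beta$ is zero.

The coordinates of the measurement error may be dependent.

The two-regressor simulation in [17] uses normal regressors, for which (X.2) fails. In that design $\mathcal B_n$ still has guaranteed coverage, while Theorem 2.4(ii) shows that no estimator is locally uniformly root-$n$ consistent.
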